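\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Lat}{\mathbb L}\newcommand{\cD}{\mathcal D}\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Domino tilings of large polygons]{Full asymptotics for the number of domino tilings of large polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the logarithm of the number of domino tilings of a dilated lattice polygon $L\Omega$ down to constant order, with an error $O(L^{-1/5})$. The sides may have any primitive direction with odd coordinate sum, and no Temperleyan condition is imposed. The coefficient of $\log L$ is explicit in terms of the angles and the colour imbalances of the corners. Up to local terms, the constant is given by a Dirac determinant and a Coulomb energy.
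\end{abstract}
\maketitle

\section{Introduction}

Let $Z_{m,n}$ be the number of domino tilings of an $m\times n$ rectangle. It was evaluated in 1961 by Kasteleyn \cite{Ka} and by Temperley and Fisher \cite{TF}. Ferdinand \cite{Fe} deduced that, for even $m,n\to\infty$ with fixed ratio,
\begin{equation}\label{ferd}
\log Z_{m,n}=\frac{\mathcal G}{\pi}mn+\Big(\frac{\mathcal G}{\pi}-\frac12\log(1+\sqrt2)\Big)(m+n)+c(m/n)+o(1),
\end{equation}
where $\mathcal G$ is Catalan's constant. For other shapes the leading term is known in great generality \cite{CKP}, but the lower-order terms are very sensitive to the boundary. Kenyon \cite{Ke} obtained them for Temperleyan approximations of rectilinear polygons and found an additional term of order $\log L$. Tilings of such regions correspond to spanning trees, so that their number is the determinant of a graph Laplacian. Expansions of Laplacian determinants on more general polygons and surfaces are due to Finski \cite{Fi}, Izyurov and Khristoforov \cite{IK} and Greenblatt \cite{Gr}. These are the results closest to ours.

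The Temperleyan condition is restrictive. It fails for the rectangles in \eqref{ferd} and for every polyomino dilated by an even factor. For such polyominoes, and for the so-called hedgehog domains, Russkikh \cite{Ru1,Ru2} proved convergence of the inverse Kasteleyn matrix. To our knowledge, an expansion like \eqref{ferd} is not known for them beyond rectangles. For slanted sides which are cut out of the lattice in the obvious way, even convergence of the inverse appears to be open. Conformal field theory predicts the answer: it should combine the corner formula of Cardy and Peschel \cite{CP} with the energy of the jumps of the boundary height function. See \cite{Al} for this picture in a rectangle.

In this paper we prove such an expansion for all tileable simple lattice polygons whose sides favour neither colour of the chessboard. Informally, the number $Z(L\Omega)$ of tilings obeys
\begin{equation}\label{informal}
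\log Z(L\Omega)=\frac{\mathcal G}{\pi}|\Omega|L^2+A_1L+\sum_v\Big(\frac{\pi^2-\theta_v^2}{24\pi\theta_v}-\frac{\pi q_v^2}{2\theta_v}\Big)\log L+A_2+O(L^{-1/5}).
\end{equation}
Here $\theta_v$ is the angle at the vertex $v$, and $q_v\in\frac14\Z$ is the excess of black over white cells in that corner.

The organising idea is Dietlein's iterated regularization \cite{Di}. He expands the trace of a function of a truncated operator by successively subtracting model operators attached to the faces of the domain. We apply this to the heat operator of the Kasteleyn matrix; related subtractions for Laplacians appear in \cite{IK,Gr}. The scheme controls times below $L^2$. Larger times require a continuum limit, and since there is no random walk representation, this is where most of the work lies. We treat the half-plane models by Wiener--Hopf factorization, see \cite{AB} for a related analysis in physics, and the corner models by weighted estimates in the spirit of Kondratiev \cite{Ko}. The main point is that a corner cannot carry slowly growing null vectors of both colours. This resembles Coburn's lemma for Toeplitz operators, and its proof starts from a sign argument related to the maximum principles in \cite{KS,CLR}. The Coulomb energy comes from an anomaly computation in the manner of Quillen \cite{Qu}, whose method was brought to dimers by Dub\'edat \cite{Du}.

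Section~\ref{s2} contains the model and the main result, Theorem~\ref{main}. We divide it into an analytic statement, Theorem~\ref{analytic}, and a statement about traces, Theorem~\ref{algebraic}. Their proofs occupy Sections~\ref{s3} and~\ref{s4}.

\section{Model and Result}\label{s2}

\subsection{Model}
We identify $\R^2$ with $\C$ and a unit cell with its centre $x\in\Lat:=(\Z+\frac12)^2$. The cell is black if $\gamma(x):=(-1)^{x_1+x_2-1}=1$, and white otherwise. For an open set $W$ consider the graph with vertex set $\Lat\cap W$ whose edges are the unit segments contained in $W$. Let $Z(W)$ be its number of perfect matchings. If $W$ is convex or a polyomino, this is the number of domino tilings of the union of the cells with centre in $W$.

Let $\Omega$ be the interior of a simple polygon with vertices $v\in\Z^2$ and angles $\theta_v\in(0,2\pi)$. We orient its sides counterclockwise and write them as $e=m_e\hat e$, with $m_e\in\mathbb N$ and a primitive vector $\hat e=(e_1,e_2)$. Throughout, $L$ runs through the integers of one fixed parity. The tangent cone $C_v$ of $L\Omega$ at $Lv$ is then independent of $L$ up to translations in $2\Z^2$. We assume the following.
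\begin{itemize}
\item[$(\mathcal A_1)$] $e_1+e_2$ is odd for every side.
\item[$(\mathcal A_2)$] $Z(L\Omega)>0$ for infinitely many $L$.
\end{itemize}
By $(\mathcal A_1)$, translation by $\hat e$ exchanges the colours, and no point of $\Lat$ lies on a side. Pick's formula for $\Z^2\cup\Lat$ and for $\Z^2$ shows that $L\Omega$ contains exactly $|\Omega|L^2$ points of $\Lat$. For $\chi\in C_c^\infty(\C)$ equal to $1$ near $0$, the \emph{charge} of a vertex is
\begin{equation}\label{charge}
q_v:=\lim_{r\to\infty}\sum_{x\in\Lat\cap C_v}\gamma(x)\chi\big((x-Lv)/r\big).
\end{equation}
Alternating sums of a slowly varying function over $\Z$ are smaller than any power of $r^{-1}$, and over a half-line they tend to half the first term. So for a convex cone, $4q_v$ is the sum of $\gamma$ over the parallelogram spanned by the primitive vectors of its two rays. A reflex cone has the opposite charge of its complement. By a partition of unity, $\sum_{x\in L\Omega}\gamma(x)\to\sum_vq_v$. Hence $(\mathcal A_2)$ implies that $\sum_vq_v=0$ and that $L\Omega$ has equally many cells of both colours for large $L$.

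The Kasteleyn operator of $W$ is
\[
(Ku)(x):=\sum_{y\sim x}(y-x)u(y).
\]
Let $P_x$ be the orthogonal projection of $\C$ onto $\R$ if $x_2-\frac12$ is even, and onto $i\R$ otherwise. Then $K$ commutes with $P=(P_x)$, and we work in the real Hilbert space of functions with $u=Pu$. The operator $K$ exchanges the colours and is antisymmetric for the real form $(u,u'):=\sum uu'$. For smooth $F$, away from the boundary,
\begin{equation}\label{taylor}
KPF=4P\db F+O(|\nabla^2F|).
\end{equation}
By Kasteleyn's theorem \cite{Ka}, the determinant of the black-to-white block of $K$ on $L\Omega$ has modulus $Z(L\Omega)$. A \emph{null vector} is a function $u\ne0$ supported on one colour with $Ku=0$. By $(\mathcal A_2)$, no cone $C_v$ carries a finitely supported null vector.

Divide the plane into $2\times2$ blocks with corners in $2\Z^2$. For $u$ of one colour, let $Ju$ be equal on each block to the sum of the two values of $u$ there. Then $V:=J/2$ is an isometry into $L^2(\C;\C)$, which we regard as a real Hilbert space.

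Finally, let $\tau$ be the unit tangent of $\partial\Omega$, and let $T_0:=4\db$ with the boundary condition $\bar F=\tau F$. The map $F\mapsto(F,\bar F)$ identifies the complexification of $F\mapsto\overline{T_0F}$ with $2iD_\Omega$, where $D_\Omega$ is the Dirac operator with infinite-mass boundary conditions. We use the following result of Pizzichillo and Van Den Bosch \cite{PV}. The operator $D_\Omega$ has exactly one selfadjoint realization with domain in $H^{1/2}$. This domain is spanned by the $H^1$-functions which satisfy the boundary condition and by one cut-off singular solution, of order $|z-v|^{\pi/(2\theta_v)-1/2}$, for each reflex vertex. In particular, $T_0$ is minus its transpose for the form $\Re\int FG$, and the eigenvalues of $D_\Omega^2$ grow at least like a power. We will see that none of them vanishes. Their zeta-regularized product is denoted by $\det_\zeta D_\Omega^2$.

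\subsection{Main result}
Let $\psi$ map $\Omega$ conformally onto the upper half-plane, with all $x_v:=\psi(v)$ finite, and let $A_v:=\lim_{z\to v}|\psi(z)-x_v|\,|z-v|^{-\pi/\theta_v}$. We set
\begin{align*}
\varkappa&:=\sum_v\Big(\frac{\pi^2-\theta_v^2}{24\pi\theta_v}-\frac{\pi q_v^2}{2\theta_v}\Big),\\
\mathcal E&:=\frac12\sum_{v\ne v'}q_vq_{v'}\log|x_v-x_{v'}|+\frac12\sum_vq_v^2\log A_v ,
\end{align*}
where the double sum runs over ordered pairs.

\begin{theorem}\label{main}
There are real numbers $s(\hat e)$, depending only on $\hat e$, and $\kappa(C)$, depending only on the cone $C$ modulo $2\Z^2$, such that under $(\mathcal A_1)$ and $(\mathcal A_2)$
\begin{equation}\label{expansion}
\begin{split}
\log Z(L\Omega)={}&\frac{\mathcal G}{\pi}|\Omega|L^2+L\sum_em_es(\hat e)+\varkappa\log L\\
&+\sum_v\kappa(C_v)+\frac12\log{\det}_\zeta D_\Omega^2+\mathcal E+O(L^{-1/5}).
\end{split}
\end{equation}
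\end{theorem}

\begin{remarks}
(i) For a polyomino all charges are $\pm\frac14$. Convex corners do not contribute to $\varkappa$, in agreement with \eqref{ferd}, and $k$ reflex corners give $\varkappa=-k/18$. Assumption $(\mathcal A_2)$ always holds for even $L$.

(ii) The triangle with vertices $(0,0)$, $(2,0)$, $(0,1)$ is tileable for even $L$, two rows at a time. Its charges are $\frac14,\frac14,-\frac12$, and
\[
\varkappa=\frac{\pi}{96\arctan(1/2)}-\frac{\pi}{12\arctan2}-\frac1{48}.
\]

(iii) The proof uses $(\mathcal A_2)$ only through $\sum_vq_v=0$ and the absence of finitely supported null vectors on the cones. These two conditions therefore imply tileability for all large $L$.

(iv) Along a side with $e_1$ and $e_2$ both odd, one colour is in excess and the boundary height function has non-zero slope, as in the Aztec diamond. Such sides are not covered, nor are polygons with holes. We do not compute $s$ and $\kappa$.
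\end{remarks}

The inverse of $K$ may be large near corners of large charge. We compensate for this by a change of gauge. Fix a smooth function $\ell$ with $\ell(r)=\log r$ for $r\le\frac12$ and $\ell(r)=0$ for $r\ge1$. Let $R$ be a second length scale with
\[
\Lambda R\le L\le8\Lambda R,
\]
where $\Lambda=\Lambda(\Omega)$ is a sufficiently large constant. For real numbers $\alpha$ and $\beta_v$ with $\sum_v\beta_v=0$, define on $L\Omega$
\[
\varphi(z):=-\sum_v\frac{\pi\beta_v}{\theta_v}\,\ell\Big(\frac{|z-Lv|}R\Big),\qquad
\Phi(z):=i\alpha-\sum_v\beta_v\log\big(\psi(z/L)-x_v\big).
\]
The function $\Phi-\varphi$ is bounded uniformly in $L$. Let $K_\varphi$ be the black-to-white block of $e^{-\varphi}Ke^{\varphi}$, and let $T_\varphi:=e^{\Phi-\varphi}T_0e^{\varphi-\Phi}$, both on $L\Omega$.

\begin{theorem}\label{analytic}
Assume $(\mathcal A_1)$ and $(\mathcal A_2)$. There are $\alpha$ and $(\beta_v)$ with $\sum_v\beta_v=0$ such that $K_\varphi$ is invertible for large $L$ and
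\begin{equation}\label{conv}
\big\|VK_\varphi^{-1}V^*-T_\varphi^{-1}\big\|\le CL^{3/4}.
\end{equation}
\end{theorem}

Here $T_\varphi^{-1}$, whose norm is of order $L$, is extended by zero outside $L\Omega$.

\begin{theorem}\label{algebraic}
Assume $(\mathcal A_1)$ and the conclusion of Theorem~\ref{analytic}. Then $\beta_v=q_v$ for all $v$, and \eqref{expansion} holds.
\end{theorem}

Constants $C,c>0$ may depend on $\Omega$ but not on $L$ or $R$.

\section{Proof of Theorem \ref{analytic}}\label{s3}

We first find the boundary condition that a straight side imposes in the limit. A compactness argument then shows that the only obstructions to a weighted bound for $K^{-1}$ are null vectors on the cones. We locate their growth exponents, which determines the $\beta_v$. The rate in \eqref{conv} follows by duality.

\subsection{Straight sides}
Let $H$ be the half-plane to the left of a side. With the origin at a point of $\Z^2\cap\partial H$, the cells of $H$ are those with $n(x):=e_1x_2-e_2x_1-\frac12\in\{0,1,2,\dots\}$.

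\begin{lemma}\label{half}
For $u\in\ell^2(\Lat\cap H)$ and $1\le s\le r$,
\begin{equation}\label{nc}
\|u\|_{\ell^2(n\le s)}\le C(s/r)^{1/2}\big(\|u\|+r\|Ku\|\big).
\end{equation}
Moreover, $H$ carries a black null vector $u_H^+$ and a white null vector $u_H^-$ with $u_H^\pm(x)=P_x\eta_\pm+O(e^{-cn(x)})$, where $\eta_\pm\in\C\setminus\{0\}$.
\end{lemma}

\begin{proof}
We allow complex values of $u$. The function $n$ labels the orbits of $\Z\hat e$ in $\Lat$ bijectively. Put $\xi=k\hat e/|\hat e|^2$. On functions $e^{i\xi\cdot x}f(n(x))$, the operator $K$ acts as the Toeplitz operator $T(\sigma_k)$ with the scalar symbol
\[
\sigma_k(e^{i\omega})=2i\big[\sin(\xi_1+e_2\omega)+i\sin(\xi_2-e_1\omega)\big].
\]
As $|e_1|\ne|e_2|$, this is a Laurent polynomial of degree $m=\max|e_j|$ in both $z=e^{i\omega}$ and $z^{-1}$, with unimodular extreme coefficients. It has no zero on the unit circle unless $k\in\pi\Z$. Conjugation by $\gamma$ changes the sign of $K$ and, by $(\mathcal A_1)$, shifts $k$ by $\pi$. So it suffices to consider $|k|\le\pi/2$, and the winding number of $\sigma_k$ is the same for all $k\notin\pi\Z$. Since $\sigma_{-k}(1/z)=-\sigma_k(z)$, it is zero. Therefore $\sigma_k=c_k\sigma^-\sigma^+$, where $|c_k|\ge1$ and
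\[
\sigma^+(z)=\prod_{j=1}^m(1-z/z_j),\qquad\sigma^-(z)=\prod_{j=1}^m(1-z_j'/z),\qquad|z_j'|<1<|z_j|.
\]
Consequently $T(\sigma_k)^{-1}=c_k^{-1}T(1/\sigma^+)T(1/\sigma^-)$.

The zeros of $\sigma_0$ on the circle are $\pm1$, and they are simple. For small $k$ they move to $\omega=-ik/|\hat e|^2+O(k^2)$ and $\omega=\pi+ik/|\hat e|^2+O(k^2)$. So one of them, $z_1$, belongs to $\sigma^+$ and the other one, $z_1'$, to $\sigma^-$. Up to $O(e^{-cn})$, the $n$-th coefficients of $1/\sigma^+$ and $1/\sigma^-$ are bounded multiples of $z_1^{-n}$ and $(z_1')^n$. In the matrix product the main term is a geometric sum with ratio close to $-1$. Hence
\[
|T(\sigma_k)^{-1}(n,n')|\le Ce^{-c|k||n-n'|},
\]
and this bound is clear for $k$ away from $0$. It gives $|f(n)|\le C|k|^{-1/2}\|T(\sigma_k)f\|$. For $|k|<1/r$ we use this with $1/r$ in place of $k$, which changes $T(\sigma_k)$ by $O(1/r)$. Thus $|f(n)|^2\le Cr^{-1}(\|f\|+r\|T(\sigma_k)f\|)^2$ for all $k$. Summing over $n\le s$ and integrating over $k$ proves \eqref{nc}.

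At $k=0$ the factorization becomes $\sigma_0=c(z^{-1}-z)\tilde\sigma^-\tilde\sigma^+$, where $\tilde\sigma^\pm$ contain the remaining roots. The Taylor coefficients $f(n)$ of $1/((1-z^2)\tilde\sigma^+)$ satisfy $T(\sigma_0)f=0$. Moreover, $f(n)=a+b(-1)^n+O(e^{-cn})$ with $a\ne0$. On each colour the parity of $n$ is determined by the row, and both parities occur. Restrict $f\circ n$ to one colour, multiply by a suitable constant and apply $P$ to obtain $u_H^\pm$.
\end{proof}

\begin{lemma}\label{weak}
Let $B$ be a disc of radius $r\ge1$ such that $W$ coincides in $2B$ with $\C$ or with $H$. Let $u$ be black and $N:=\|u\|_{2B}+r\|Ku\|_{2B}$. Then
\begin{equation}\label{transl}
\|Ju(\cdot+h)-Ju\|_{L^2(B)}\le C\big((1+|h|)/r\big)^{1/3}N\qquad(|h|\le r/4).
\end{equation}
If $G\in H^1(W)$ is supported in $B$ and has boundary values in $\eta_-\R$, then
\begin{equation}\label{weakform}
\Big|\Re\int_W\big(G\,JKu+4Ju\,\db G\big)\Big|\le Cr^{-1/4}N\|\nabla G\|.
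\end{equation}
The same holds with the colours exchanged.
\end{lemma}

\begin{proof}
After multiplying $u$ by a cut-off we may assume $W=H$; the plane is simpler. On the full lattice the symbol of $K$ has modulus $2(\sin^2\xi_1+\sin^2\xi_2)^{1/2}$, so $\|Ku\|$ controls the differences of $u$ over two steps. At distance at least $d\le r$ from $\partial H$, these differences therefore have norm at most $CN/d$. In the remaining strip we use \eqref{nc}. The choice $d=(1+|h|)^{2/3}r^{1/3}$ gives \eqref{transl}.

Extend $G$ by reflecting $\Re(G/\eta_-)$ evenly and $\Im(G/\eta_-)$ oddly. Let $G_s$ be its mollification at scale $s=r^{1/4}$ with a radial kernel. It obeys the same boundary condition. Moving the mollifier onto $1_HJu$, we see from \eqref{nc} and \eqref{transl} that replacing $G$ by $G_s$ costs at most $C(s/r)^{1/3}N\|\nabla G\|$. On the white cells we put
\[
u':=PG_s+g\,(u_H^--P\eta_-),\qquad g:=\Re(G_s/\eta_-).
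\]
Then $u'=gu_H^-+P(G_s-g\eta_-)$, where $Ku_H^-=0$ and $G_s-g\eta_-$ vanishes on $\partial H$. Taylor's formula yields
\[
|Ku'-4P\db G_s|\le C\big(|\nabla^2G_s|+e^{-cn}|\nabla G_s|\big),\qquad|u'-PG_s|\le Ce^{-cn}|G_s|,
\]
with maxima over bounded neighbourhoods on the right. We insert this in $(Ku,u')+(u,Ku')=0$ and replace sums by integrals. The errors are controlled by $\|\nabla^2G_s\|\le Cs^{-1}\|\nabla G\|$, by $\|e^{-cn}u\|\le Cr^{-1/2}N$ and by $\|e^{-cn}G_s\|\le Cr^{1/2}\|\nabla G\|$. This proves \eqref{weakform}.
\end{proof}

We will use the lemma as a compactness statement. Suppose that $r_j\to\infty$, that the $Ju_j(r_j\,\cdot)$ are bounded in $L^2$ locally away from the vertices, and that $r_j(JKu_j)(r_j\,\cdot)\to g$ there. By \eqref{transl}, a subsequence converges strongly in $L^2$ on such sets. By \eqref{weakform}, the limit solves $4\db F=g$ with the weak boundary condition $F\eta_-\hat e\in\R$. Where $g=0$, reflection shows that $F$ is holomorphic up to the open sides. Applied to $u_H^+$, this gives
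\begin{equation}\label{dual}
\eta_+\eta_-\hat e\in\R.
\end{equation}
So the \emph{black boundary condition} is $F\in\eta_+\R$, and the \emph{white} one is $G\in\eta_-\R$.

\subsection{A weighted estimate}
Put
\[
\lambda_v^\pm(\beta):=\frac\pi{\theta_v}\Big(\frac12\mp\beta\Big)-\frac12 .
\]
Place the apex of $C_v$ at $0$. A holomorphic function on $C_v$ with the black boundary condition is a Laurent series in the powers $z^{\lambda_v^+(\beta)}$, where $\beta$ runs through a coset $\mathcal Q_v$ of $\Z$. By \eqref{dual}, the white exponents are $\lambda_v^-(\beta)$, $\beta\in\mathcal Q_v$. We measure sizes by quadratic means over dyadic annuli. A non-zero solution of size $O(|z|^a)$ on the whole cone then exists only if $a$ is an exponent. We refer to this as Liouville's property. Note that
\begin{equation}\label{sumexp}
\lambda_v^+(\beta)+\lambda_v^-(\beta')=-1+\frac\pi{\theta_v}(1+\beta'-\beta).
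\end{equation}

Choose $\beta_v\in\mathcal Q_v$ for all $v$. A constant multiple of $(\psi')^{1/2}\prod_v(\psi-x_v)^{-\beta_v}$ satisfies the black condition on all sides. On the side containing $\psi^{-1}(\infty)$ this forces $\sum_v\beta_v\in\Z$. Divide by this function and reflect. We find that the black holomorphic functions on $\Omega$ of size $O(|z-v|^{\lambda_v^+(\beta_v)})$ at all vertices correspond to the real polynomials of degree less than $\sum_v\beta_v$. Likewise, the white ones of size $O(|z-v|^{\lambda_v^-(\beta_v)})$ correspond to the real polynomials of degree less than $-\sum_v\beta_v$. The same argument with $\beta_v=0$ shows that $T_0$ has no kernel.

Let $\rho$ be the distance to the nearest vertex of $L\Omega$, or to the apex of a cone. For $a=(a_v)$ we define
\[
M_u(x):=\Big(\rho(x)^{-2}\sum_{|y-x|\le\rho(x)/2}|u(y)|^2\Big)^{1/2},\qquad\|u\|_a:=\sup_x\frac{M_u(x)}{w_a(x)} .
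\]
The weight is $w_a(x)=\prod_v(|x-Lv|/L)^{a_v}$ on $L\Omega$, and $w_a=\rho^{a_v}$ on $C_v$.

\begin{lemma}\label{stab}
Let $\beta_v\in\mathcal Q_v$ with $m:=-\sum_v\beta_v\ge0$, and let $\lambda_v^+(\beta_v+1)<a_v<\lambda_v^+(\beta_v)$. Let $\mathcal N_v$ be the space of black solutions of $Ku=0$ on $C_v$ with $\|u\|_a<\infty$. Then $\mathcal N_v$ has finite dimension, and
\[
m\le\sum_v\dim\mathcal N_v .
\]
If all $\mathcal N_v$ are trivial, then $\|u\|_a\le C\|\rho Ku\|_a$ for large $L$ and all black $u$ on $L\Omega$. The same holds for white functions, with $\lambda_v^+(\beta_v+1)$, $\lambda_v^+(\beta_v)$, $m$ replaced by $\lambda_v^-(\beta_v-1)$, $\lambda_v^-(\beta_v)$, $\sum_v\beta_v$.
\end{lemma}

\begin{proof}
If $\dim\mathcal N_v=\infty$, there are elements of norm one which vanish on larger and larger discs around the apex. Rescale them at points where the supremum in the norm is nearly attained. By compactness we get a non-zero solution of size $O(|z|^{a_v})$, contrary to Liouville's property. So we can fix sets $X_v$ of $\dim\mathcal N_v$ cells such that only $0\in\mathcal N_v$ vanishes on $X_v$.

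Let $G_1,\dots,G_m$ be a basis of the white solutions on $\Omega$ described above. Choose $g_j\in C_c^\infty(\Omega)$ with $\Re\int g_jG_k=\delta_{jk}$. We claim that, for large $L$, all $c\in\R^m$ and all black $u$ which vanish on the sets $X_v$,
\begin{equation}\label{bordered}
\|u\|_a+|c|\le C\Big\|\rho\Big(Ku-L^{-1}\sum_jc_jPg_j(\cdot/L)\Big)\Big\|_a ,
\end{equation}
where $Pg_j$ is restricted to the white cells. Otherwise there is a sequence along which the left side is $1$ and the norm on the right tends to $0$.

At scale $L$, a subsequence converges to a solution of $4\db F=\sum_jc_jg_j$ with the black boundary condition and of size $O(|z-v|^{a_v})$. By the Laurent expansion, $F$ has size $O(|z-v|^{\lambda_v^+(\beta_v)})$. Multiply by $G_k$ and integrate by parts. The sides do not contribute by \eqref{dual}, and the vertices do not by \eqref{sumexp}. Hence $c=0$, and then $F=0$ because $\sum_v\beta_v\le0$. So $\|u\|_a\to1$, and the supremum is attained at points $x$ with $\rho(x)=o(L)$. Divide $u$ by $w_a(x)$. If $\rho(x)\to\infty$ along a subsequence, rescaling by $\rho(x)$ contradicts Liouville's property. If $\rho(x)$ stays bounded, a pointwise limit is a non-zero element of some $\mathcal N_v$ which vanishes on $X_v$. This proves \eqref{bordered}.

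The linear map in \eqref{bordered} is thus injective. Since there are as many black as white cells, $m-\sum_v\dim\mathcal N_v\le0$. If all $\mathcal N_v$ are trivial, then $m=0$, and \eqref{bordered} is the asserted bound.
\end{proof}

\subsection{Null vectors on a cone}
Fix a cone $C_v$ with apex $0$. The \emph{growth exponent} of a polynomially bounded null vector is $\inf\{a:\|u\|_a<\infty\}\in[-\infty,\infty)$.

\begin{lemma}\label{blow}
Let $u$ be a null vector with growth exponent $\lambda>-\infty$. Every sequence $r_j\to\infty$ has a subsequence along which suitable real multiples of $Ju(r_j\,\cdot)$ converge in $L^2_{\rm loc}$ to a non-zero multiple of $z^\lambda$. In particular, $\lambda$ is one of the exponents of its colour.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ so that $[\lambda-\epsilon,\lambda+\epsilon]$ contains no exponent except possibly $\lambda$. For dyadic $r$ let $X(r)$ be the maximum of $r^{-\lambda}M_u$ on $\{r\le\rho<2r\}$. Given a large $r$, let $r'$ maximize $X(r')\min(r'/r,r/r')^\epsilon$.

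If $r'$ stayed bounded along a sequence $r\to\infty$, we would get $X(r'')\le C(r'')^{-\epsilon}$ for all $r''$, contrary to the definition of $\lambda$. So $r'\to\infty$. Rescale $u$ by $r'$ and normalize it on the annulus of radius $r'$. If $r'/r\to0$ along a subsequence, the limit is non-zero and of size $O(|z|^{\lambda-\epsilon})$. If $r'/r\to\infty$, it is of size $O(|z|^{\lambda+\epsilon})$. Both contradict Liouville's property. Hence $r'$ is comparable to $r$. The limit is then non-zero and of size $O(|z|^{\lambda-\epsilon}+|z|^{\lambda+\epsilon})$, so it is a multiple of $z^\lambda$.
\end{proof}

\begin{lemma}\label{coburn}
If $u^+$ is a black and $u^-$ a white null vector on $C_v$, both polynomially bounded, then their growth exponents satisfy $\lambda_++\lambda_->-1$.
\end{lemma}

\begin{proof}
\emph{Step 1: an acyclic flow.} For a black cell $x$ and an adjacent white cell $y$, regard $j(x,y):=u^+(x)(x-y)u^-(y)\in\R$ as a flow from $x$ to $y$. It is divergence-free. Orient the edges with $j\ne0$ along the flow. In a unit square the two cells of each colour lie in different rows, and the four factors $x-y$ have product $-1$. So the product of the four values $j(x,y)$ is at most $0$, whereas it would be positive for an oriented square.

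There is no longer oriented cycle either. Suppose there is one, and add small generic multiples of $P(1+i)$ to $u^\pm$ on their respective colours. The cycle stays oriented, and all edges inside it become oriented. No source or sink appears strictly inside, because constants solve the equation on the full lattice. Within this region take an oriented cycle that encloses the fewest squares. An edge strictly inside it could be prolonged in both directions to produce a smaller one. So it is an oriented square, which is impossible.

Now assume $\lambda_++\lambda_-<-1$. The sum of $|j|$ over $\{r\le\rho<2r\}$ is $o(r)$. So there are arbitrarily large circles across which the sum of $|j|$ is arbitrarily small. Inside such a circle, an acyclic flow is a sum of flows along paths which enter and leave through the circle. Hence $j=0$. In other words,
\begin{equation}\label{nonadj}
\text{no cell of }S^+:=\supp u^+\text{ is adjacent to a cell of }S^-:=\supp u^- .
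\end{equation}

\emph{Step 2: the supports must meet.} By symmetry we may assume $\lambda_+<-\frac12$. Then $|u^+|$ cannot be a non-zero constant along a diagonal ray. Let $x\in S^+$ and $d\in\{\pm1,\pm i\}$. If the edge from $x$ to $x+d$ lies in $C_v$, the equation at $x+d$ shows that one of $x+2d$ and $x+d\pm id$ is in $S^+$ and adjacent to $x+d$. Call such a move a $d$-step.

Use the coordinates $s=x_1+x_2$ and $t=x_1-x_2$. An $i$-step changes $(s,t)$ by $(2,-2)$, $(0,-2)$ or $(2,0)$. If from some point on only the last move were available, the equation would make $|u^+|$ constant along a diagonal ray. So we can choose $i$-steps such that $s$ never decreases and $t\to-\infty$, unless the boundary stops us. The analogous statement holds for each $d$.

The set $S^+$ is unbounded. Take a point of it at a large distance $N$, without loss of generality in the sector $s,t\ge0$. By $(\mathcal A_1)$ no side is diagonal. So far parts of thin sectors around the diagonal rays do not meet $\partial C_v$, and by $1$-steps we may arrange $s,t\ge cN$. From there take $i$-steps until $t\le-cN$, with a smaller $c$. Continue with $(-1)$-steps until $s\le-cN$, again with a smaller $c$, and so on around the apex. This path stays at distance at least $cN$ from the apex. Outside the thin sectors each edge from $x$ to $x+d$ turns counterclockwise. Hence, after at most five stages, the path is stopped by the side which bounds $C_v$ in the counterclockwise direction. In the same way we reach the other side. We have obtained crosscuts of $C_v$, arbitrarily far from the apex, which are lattice paths with all their black cells in $S^+$.

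Call two cells of $S^-$ linked if they have a common neighbour. The restriction of $u^-$ to a linked component is again a null vector, so each component is infinite. Thus there is an infinite lattice path with all its white cells in $S^-$. It shares a cell with one of the crosscuts, which contradicts \eqref{nonadj}.

\emph{Step 3: the borderline case.} Assume $\lambda_++\lambda_-=-1$. For a radial cut-off $\chi$ equal to $1$ near $0$, antisymmetry gives $(K(\chi(\cdot/r)u^+),u^-)=0$. The left side involves only the commutator $[K,\chi(\cdot/r)]$. By Lemma~\ref{blow} we can pass to the limit and obtain $\Re\int_{C_v}FG\,\db\chi=0$, where $FG=c/z$ with $c\ne0$. The constant $c$ is real by \eqref{dual}. But then the integral equals $-c\theta_v/2$, a contradiction.
\end{proof}

\subsection{End of the proof}
In Lemma~\ref{stab} let one $\beta_v$ tend to $-\infty$ and keep the others fixed. This shows that $C_v$ carries polynomially bounded black null vectors, and similarly white ones. By Lemma~\ref{coburn}, the growth exponents of each colour are bounded below. By Lemma~\ref{blow}, the smallest ones are $\lambda_v^+(\beta_v)$ and $\lambda_v^-(\beta_v')$ for some $\beta_v,\beta_v'\in\mathcal Q_v$. Lemma~\ref{coburn} and \eqref{sumexp} give $\beta_v'\ge\beta_v$. With these choices all spaces $\mathcal N_v$ in Lemma~\ref{stab} are trivial, so that $\sum_v\beta_v\ge0\ge\sum_v\beta_v'$. Hence $\beta_v=\beta_v'$ and $\sum_v\beta_v=0$.

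These are the numbers in the theorem. We choose $\alpha$ such that multiplication by $e^\Phi$ turns the boundary condition of $T_0$ into the black one. Then $e^{-\Phi}$ turns it into the white one.

Since $\theta_v<2\pi$, Lemma~\ref{stab} applies with $a_v=-\pi\beta_v/\theta_v-\frac14$, for which $w_a$ is comparable to $e^\varphi(\rho/L)^{-1/4}$. So $K_\varphi$ is invertible. Let $\|f\|=1$ and $u=K_\varphi^{-1}f$. On discs $B$ of radius $c\rho$ at distance $\rho$ from the vertices, the lemma gives
\begin{equation}\label{ubound}
\|u\|_B\le C\rho^{3/4}L^{1/4}.
\end{equation}
Let $g\in L^2(L\Omega)$ with $\|g\|=1$, and let $G$ solve $T_\varphi^tG=g$, where the transpose refers to $\Re\int FG$. Thus $\tilde G:=e^{-\varphi}G$ obeys the white boundary condition and $4\db\tilde G=-e^{-\varphi}g$. We have $H^1\subset L^8$, and the singular exponents of $T_0$ exceed $-\frac14$. The closed graph theorem and scaling therefore give \eqref{ubound} for $G$. The local elliptic estimate on a straight boundary then yields
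\begin{equation}\label{Gbound}
\|G\|_B+\rho\|\nabla G\|_B\le C\rho^{3/4}L^{1/4}.
\end{equation}

Take a partition of unity consisting of a function $\chi_0$, supported in $\{\rho\le2L^{1/2}\}$, and of functions $\chi_j$ supported in discs $B$ as above with $\rho\ge L^{1/2}$, boundedly many on each dyadic scale. Apply \eqref{weakform} to $e^\varphi u$ and $\chi_j\tilde G$. On $B$ the weight $e^\varphi$ is constant up to a bounded factor, and on each block up to a factor $1+O(1/\rho)$. By \eqref{ubound} and \eqref{Gbound} the error is $O(\rho^{1/4}L^{1/2})$. Summation over $j$ gives
\[
\Re\int_{L\Omega}\Big((1-\chi_0)(G\,Jf-g\,Ju)-4G\,Ju\,\db\chi_0\Big)=O(L^{3/4}).
\]
By the same two bounds, all terms which contain $\chi_0$ are $O(L^{3/4})$. So is the norm of $Ju$ outside $L\Omega$, by \eqref{nc}. Finally, $\|G-VV^*G\|=O(L^{3/4})$, by \eqref{Gbound} and the Poincar\'e and trace inequalities. Taking $f=V^*\tilde f$ with arbitrary $\tilde f\in L^2(\C)$ proves \eqref{conv}. \qed

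\section{Proof of Theorem \ref{algebraic}}\label{s4}

We write $\log Z$ as a time integral of a heat trace and split it at $t_0:=R^2/\log^3R$. In the first part of the proof, iterated regularization reduces the small times to contributions of the bulk, the sides and the corners, and \eqref{conv} replaces the large times by their continuum version. The second part evaluates the latter. We then identify the $\beta_v$ and let $R\to\infty$.

Define
\[
H_\varphi:=\begin{pmatrix}0&K_\varphi^*\\K_\varphi&0\end{pmatrix},\qquad\cD_\varphi:=\begin{pmatrix}0&T_\varphi^*\\T_\varphi&0\end{pmatrix},
\]
and define $\cD_0$ in the same way from $T_0$. In both settings $\gamma=\operatorname{diag}(1,-1)$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for all $N$. We write $X\simeq Y$ if
\begin{equation}\label{local}
X-Y=a_R|\Omega|L^2+L\sum_em_eb_R(\hat e)+\sum_vc_R(C_v,\beta_v)+O(R^{-1/5}),
\end{equation}
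with coefficients which depend only on the displayed arguments.

For selfadjoint $A$ we have $e^{-tA^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}\cos(sA)\,ds$. For the continuum operators, $\cos(sA)$ propagates with finite speed \cite{CGT}. The lattice operators are uniformly bounded and of range one, so the same holds for them up to a Taylor remainder. Hence, for $t\le t_0$, localized traces of $e^{-tA^2}$ and $Ae^{-tA^2}$ are determined up to negligible errors by the operator in a $cR$-neighbourhood. If $A$ anticommutes with $\gamma$, we also have the McKean--Singer identity \cite{MS}
\begin{equation}\label{ms}
\frac d{dt}\Tr\big(\gamma\chi e^{-tA^2}\big)=-\frac12\Tr\big(\gamma[\chi,A]Ae^{-tA^2}\big).
\end{equation}

\subsection{First part of the proof}
We have $\log|\det K_\varphi|=\log Z(L\Omega)+\sum_x\gamma(x)\varphi(x)$, and the last sum consists of corner terms. Therefore
\begin{equation}\label{logdet}
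\log Z(L\Omega)\simeq-\frac14\int_0^\infty\big(\Tr e^{-tH_\varphi^2}-|\Omega|L^2e^{-t}\big)\frac{dt}t .
\end{equation}
Let $k(t,x)$ be the diagonal of $e^{-tH_\varphi^2}$. We compare it with three kinds of models. Let $k_0(t)$ be the diagonal for the plane and $k_e(t,x)$ that for the half-plane $H_e$ along the side $e$, both without weights. Let $k_v(t,x)$ be the diagonal for $C_v$ with the weight belonging to $v$. Let $S_e$ be the set of cells of $H_e$ whose orthogonal projection lies on the half-open side $Le$. Define a remainder $r$ by
\[
k\,1_{L\Omega}=k_0\,1_{L\Omega}+\sum_e(k_e-k_0)1_{S_e}+r .
\]
Define $r_v$ in the same way from $k_v$, the cone $C_v$ and its two rays.

Let $t\le t_0$. The difference $k_e-k_0$ is $\hat e$-periodic and decays rapidly beyond distance $cR$ from $\partial H_e$. Its sum over $S_e$ is thus exactly $Lm_e$ times a function of $t$ and $\hat e$. A cell at distance more than $CR$ from the vertices sees at most one side, and it does not see the weight. So $r$ and the $r_v$ are negligible there, also after summation. Within distance $CR$ of $Lv$, the difference $r-r_v$ is negligible if $\Lambda$ is large. For $t\le1$ all these errors carry an extra factor $t$. Consequently, the part $t\le t_0$ of \eqref{logdet} has the form \eqref{local}. Its area coefficient tends to
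\begin{equation}\label{bulk}
-\frac14\int_0^\infty(k_0(t)-e^{-t})\frac{dt}t=\frac14\int_{[0,2\pi]^2}\log(4\sin^2\xi_1+4\sin^2\xi_2)\frac{d\xi}{(2\pi)^2}=\frac{\mathcal G}\pi .
\end{equation}

For $t\ge t_0$ we use \eqref{conv}. It shows that corresponding singular values $\mu$ of $K_\varphi^{-1}$ and $T_\varphi^{-1}$ differ by $O(L^{3/4})$. The function $\mu\mapsto\int_{t_0}^\infty e^{-t/\mu^2}dt/t$ has Lipschitz constant $Ct_0^{-1/2}$. The singular values of $T_\varphi^{-1}$ satisfy $\mu_n\le CLn^{-c}$, so the number of those above $L/\log^3L$ is at most a power of $\log L$. The same follows for $K_\varphi^{-1}$. The remaining ones contribute negligibly, since on the lattice there are only $O(L^2)$ of them. Hence
\begin{equation}\label{part1}
\log Z(L\Omega)\simeq-\frac14\int_{t_0}^\infty\Tr e^{-t\cD_\varphi^2}\,\frac{dt}t .
\end{equation}

\subsection{Second part of the proof}
Put $\Psi:=\varphi-\Re\Phi$. For $0\le s\le1$ let $\cD^{(s)}$ be built from $e^{-s\Psi}T_0e^{s\Psi}$, and let $\mathcal F(s)$ be the right side of \eqref{part1} with $\cD^{(s)}$ in place of $\cD_\varphi$. The operators $\cD^{(1)}$ and $\cD_\varphi$ are conjugate by the phase $e^{i\Im\Phi}$. So we have to compute $\mathcal F(1)$.

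We begin with $\mathcal F(0)$. On a cone of angle $\theta$, a function with the boundary condition of $T_0$ is, up to a constant phase, of the form
\begin{equation}\label{sep}
F=r^{-1/2}\sum_{n\in\Z}f_n(r)e^{i(\nu_n-1/2)\vartheta},\qquad\nu_n=(n+\tfrac12)\pi/\theta,
\end{equation}
with real $f_n$. The operator $2\db$ acts as $f_n\mapsto f_n'-\nu_nf_n/r$. Thus $D^2$ is the direct sum of the Bessel operators of orders $\nu_n\pm\frac12$, $n\ge0$. We compute its heat trace by Cheeger's method \cite{Ch}. For order $\nu$ the diagonal of the heat kernel is $(r/2t)e^{-r^2/2t}I_\nu(r^2/2t)$. Its integral against $\exp(-(\cosh y-1)r^2/2t)$ equals $e^{-\nu y}/(2\sinh y)$. The sum over all orders is
\[
\frac1{4\sinh(y/2)\sinh(\pi y/2\theta)} .
\]
On a half-plane, $D^2$ is the sum of a Dirichlet and a Neumann Laplacian, so that the diagonal is the constant $1/(2\pi t)$. The integral of this constant over the cone against the same Gaussian is $\theta/(4\pi\sinh^2(y/2))$. As $y\to0$, the difference of the two expressions tends to $(\theta^2-\pi^2)/(24\pi\theta)$. By locality,
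\[
\Tr e^{-tD_{L\Omega}^2}=\frac{|\Omega|L^2}{2\pi t}-\sum_v\frac{\pi^2-\theta_v^2}{24\pi\theta_v}+O(e^{-cL^2/t})\qquad(t\le L^2).
\]
The spectrum of $\cD_0^2$ consists of two copies of that of $4D_{L\Omega}^2$. The Mellin representation of the zeta function and scaling now give
\begin{equation}\label{F0}
\mathcal F(0)\simeq\frac12\log{\det}_\zeta D_{L\Omega}^2=\frac12\log{\det}_\zeta D_\Omega^2+\sum_v\frac{\pi^2-\theta_v^2}{24\pi\theta_v}\log L .
\end{equation}

Next we differentiate. The operators $e^{-s\Psi}T_0^{-1}e^{s\Psi}$ form an analytic family in a Schatten class. First-order perturbation theory for their singular values yields
\begin{equation}\label{var}
\mathcal F'(s)=\Tr\big(\gamma\Psi e^{-t_0(\cD^{(s)})^2}\big)=:\int_{L\Omega}\Psi\,\varrho_s .
\end{equation}
To evaluate the density $\varrho_s$ we make two observations. First, the map $(F,G)\mapsto(\bar G,\bar F)$ reverses the signs of $\cD_0$ and $\gamma$. For $A=\cD_0$, both traces in \eqref{ms} therefore vanish. Second, suppose that locally $h=\Re\tilde h$, where $\tilde h$ is bounded, holomorphic and real on the boundary. Then conjugating $T_0$ by $e^h$ is the same as conjugating it by the phase $e^{-i\Im\tilde h}$. So $h$ can be removed by a local unitary transformation.

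The function $\Im\Phi$ is constant on each side. Hence $\varrho_s$ is negligible at distance more than $2R$ from the vertices. Near $Lv$, with $r=|z-Lv|$, write
\[
\Re\Phi=-\frac{\pi\beta_v}{\theta_v}\log r+h_v,\qquad\Psi=\tilde\varphi_v-h_v .
\]
The function $\tilde\varphi_v$ is radial, constant for $r\le R/2$ and equal to $(\pi\beta_v/\theta_v)\log r$ for $r\ge R$. The function $h_v$ is the real part of a power series in $(z-Lv)^{\pi/\theta_v}$ which is real on both sides, and
\begin{equation}\label{hv}
h_v(Lv)=\frac{\pi\beta_v}{\theta_v}\log L-\beta_v\log A_v-\sum_{v'\ne v}\beta_{v'}\log|x_v-x_{v'}| .
\end{equation}
By the second observation, $\varrho_s$ agrees near $Lv$, up to a negligible error, with the density $\varrho_{s,v}$ for the cone with the radial weight $s\tilde\varphi_v$. By \eqref{sep}, this density is radial. We claim that
\begin{equation}\label{mass}
\int_{C_v}\varrho_{s,v}=s\beta_v .
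\end{equation}
Indeed, apply \eqref{ms} with a cut-off far from the apex, where the operator is locally equivalent to $\cD_0$. It shows that the integral does not depend on the time at which the heat kernel is taken. We let this time tend to $0$. Near the apex the density vanishes in the limit, by the first observation. Elsewhere we may reflect across the sides, under which $\tilde\varphi_v$ is even. For $T=\db+\db\phi$ on the plane one has $TT^*-T^*T=\frac12\Delta\phi$. So the density tends to $\Delta\phi/2\pi$ over $\C$ and to $\Delta\phi/\pi$ over $\R$. Since $\int_{C_v}\Delta\tilde\varphi_v=\pi\beta_v$, this proves \eqref{mass}.

The mean of $h_v$ over each arc $r=\text{const}$ is $h_v(Lv)$. The integral of $\tilde\varphi_v\varrho_{s,v}$ depends only on $s$, $R$, $\theta_v$ and $\beta_v$. Thus \eqref{var} and \eqref{mass} give
\begin{equation}\label{F1}
\mathcal F(1)\simeq\mathcal F(0)-\frac12\sum_v\beta_vh_v(Lv).
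\end{equation}

\subsection{Identification of the charges}
Let $\chi$ be a cut-off at scale $R$ which equals $1$ within distance $2R$ of $Lv$ and vanishes beyond distance $3R$. Put $I(t):=\Tr(\gamma\chi e^{-tH_\varphi^2})$. By \eqref{charge}, $I(0)\to q_v$. By \eqref{ms},
\[
I'(t)=-\frac12\sum_{x\sim y}\gamma(x)\big(\chi(x)-\chi(y)\big)H_\varphi(x,y)\big(H_\varphi e^{-tH_\varphi^2}\big)(y,x).
\]
Split $\supp\nabla\chi$ by a smooth partition of unity into pieces that see at most one side. For $t\le t_0$ we may replace $H_\varphi$ on each piece by the unweighted operator of the plane or of a half-plane. The product of the two matrix elements does not depend on the choice of Kasteleyn signs. So it is invariant under translation by $1$, respectively by $\hat e$. This translation reverses $\gamma$. We are left with alternating sums of functions which are smooth at scale $R$, and these are negligible. Hence $I(t_0)\to q_v$.

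On the other hand, $x\mapsto e^{-t_0/x^2}$ is operator Lipschitz with constant $Ct_0^{-1/2}$. By \eqref{conv}, the difference $Ve^{-t_0H_\varphi^2}V^*-e^{-t_0\cD_\varphi^2}$ has norm $O(L^{-1/5})$. As in the proof of \eqref{part1}, both operators have rank at most a power of $\log L$, up to an error that is negligible in trace norm. Moreover, $V^*\chi V=\chi+O(1/R)$. Therefore $I(t_0)=\int\chi\varrho_1+o(1)$, which tends to $\beta_v$ by \eqref{mass}. This proves $\beta_v=q_v$.

\subsection{Conclusion}
Set
\[
Y(L):=\log Z(L\Omega)-\varkappa\log L-\tfrac12\log{\det}_\zeta D_\Omega^2-\mathcal E .
\]
Formulas \eqref{part1}, \eqref{F0}, \eqref{hv} and \eqref{F1} say that $Y(L)\simeq0$. That is,
\[
Y(L)=Q_R(L)+O(R^{-1/5})\qquad(\Lambda R\le L\le8\Lambda R),
\]
where $Q_R$ is the quadratic polynomial in \eqref{local}. The difference $Q_R-Q_{2R}$ is $O(R^{-1/5})$ at all admissible $L\in[2\Lambda R,8\Lambda R]$. So its coefficient of $L^j$ is $O(R^{-j-1/5})$. Summing over $R=2^k$, we obtain a quadratic polynomial $Q=\lim_kQ_{2^k}$ with $Y(L)=Q(L)+O(L^{-1/5})$.

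The area terms in \eqref{F0} are $O(1/t_0)$ per unit area, so the leading coefficient of $Q$ is $\mathcal G|\Omega|/\pi$ by \eqref{bulk}. The linear coefficient of $Q_R$ is a linear functional, the same for all polygons, of the vector which records the sum of the $m_e$ in each direction. Its constant coefficient is such a functional of the vector which counts the cones of each type. The limits of these functionals are linear on the span of the vectors that occur. Any linear extensions define $s$ and $\kappa$. This proves \eqref{expansion}. \qed

\end{document}
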